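# Canonical Threefolds of Minimum Volume and Two Sporadic Symplectic Fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Vega and Altair, the two rigid canonical threefolds of volume $1/420$, are ample divisors on irreducible holomorphic symplectic fourfolds. These fourfolds are $\mathbb Q$-factorial and terminal, with $b_2=3$ and simply connected smooth locus. No sequence of locally trivial deformations, birational maps, quasi-étale covers and quotients relates them to a hyperkähler manifold, a torus or a Lagrangian fibration.

**2020 Mathematics Subject Classification.** 14J30, 14J42, 14B20.
**Keywords.** Canonical volume, holomorphic two-form, symplectic variety, rigidity.

## 1. Introduction

Bie, Du and Yu proved that a threefold of general type has volume at least $1/420$ [BDY1]. They then showed that the canonical models attaining this value are the hypersurfaces $X_{46}\subset\mathbb P(4,5,6,7,23)$ and two rigid threefolds, Vega and Altair [BDY2]. These two emerge from an elimination of Reid baskets and are defined by multiplication tables. Each carries a holomorphic two-form. We show that this form is the restriction of a symplectic form on a projective fourfold, and that the fourfold and the threefold determine each other.

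We work over $\mathbb C$ and write $V^\circ$ for the smooth locus of $V$. A *symplectic variety* is a normal variety $M$ with a symplectic form $\omega$ on $M^\circ$ that extends holomorphically to a resolution. A projective one is *irreducible symplectic* if $\omega$ generates the algebra of reflexive forms on every quasi-étale cover.

**Theorem 1.1 (The two fourfolds).** *Let $Z$ be Vega or Altair. There is a unique projective symplectic fourfold $M_Z$ with isolated singularities that contains $Z$ as an ample divisor. It has the following properties.*

1. *$M_Z$ is irreducible symplectic, $\mathbb Q$-factorial, terminal and singular, and $b_2(M_Z)=3$.*
2. *Both $Z^\circ$ and $M_Z^\circ$ are simply connected.*
3. *$\operatorname{Cl}(M_Z)=\mathbb Z[Z]$, and $Z$ is the only member of its linear system.*
4. *$\operatorname{Aut}M_Z=\operatorname{Aut}Z$ has order two, and its generator negates $\omega$.*

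### The two fourfolds

Let *commensurability* be the equivalence relation on projective symplectic varieties generated by birational maps, finite quasi-étale morphisms and locally trivial deformations. Deformations may pass through nonprojective Kähler varieties.

**Theorem 1.2 (Commensurability).** *Every projective symplectic variety commensurable with $M_Z$ is a locally trivial deformation of $M_Z$. In particular it is singular, has $b_2=3$, and admits no Lagrangian fibration.*

The known deformation types of irreducible symplectic varieties come from moduli of sheaves on K3 or abelian surfaces, from Lagrangian fibrations, and from terminalizations of quotients [BGMM, §1.1]. By Theorem 1.2, these constructions do not reach $M_Z$. Nor does any commensurable variety fall under the finiteness theorem for Lagrangian fibrations of [EFGMS].

Theorem 1.1 also answers the question in [BGMM, §1.4] whether $b_2=3$ can occur with simply connected smooth locus. The example of Fu and Menet with $b_2=3$ is a quotient by a group of order $11$ [FM]. Examples with simply connected smooth locus and $b_2=4$ appear in [Me] and [DKPW].

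Combining Theorem 1.1 with [BDY1, BDY2] characterizes the two fourfolds numerically.

**Corollary 1.3 (Minimum degree).** *Let $M$ be a projective symplectic fourfold with isolated singularities, and let $X\subset M$ be an ample prime divisor with canonical singularities. Then $X^4\ge1/420$, with equality exactly for the two pairs $(M_Z,Z)$.*

### The symplectic extension

Let $X$ be a projective variety of dimension $2n-1\ge3$ with isolated canonical singularities. A two-form $\sigma$ on $X^\circ$ extends to a resolution [GKKP], so it is closed. We call $\sigma$ *nondegenerate* if

- **(a)** $\sigma^{n-1}$ has no zero on $X^\circ$;
- **(b)** each singular point has a punctured neighbourhood that is a hypersurface in a holomorphic symplectic manifold whose form restricts to $\sigma$.

**Theorem 1.4 (Symplectic extension).** *Suppose that $K_X$ is ample and $\sigma$ is nondegenerate. Then $X$ is an ample $\mathbb Q$-Cartier divisor on a projective symplectic variety $(M,\omega)$ with isolated singularities, and $\omega|_{X^\circ}=\sigma$. The pair $(M,\omega)$ is unique up to a unique isomorphism restricting to the identity on $X$.*

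The local model is that of Gotay's coisotropic embedding theorem [Go]. His global construction uses a splitting of the tangent bundle, which we replace by a vanishing theorem. Algebraization by a graded ring follows the classical treatment of ample normal bundles [Ha]. The analogous problem for curves is the extension of a canonical curve to a K3 surface [Wa, ABS].

We prove Theorem 1.4 first, then verify its hypotheses for Vega and Altair, and finally compute the invariants of the fourfolds. The properties of the two threefolds listed in Section 3.1 are quoted from [BDY2], where several rest on exact machine computation. The other calculations can be checked by hand. We do not determine the singularities of $M_Z$ away from $Z$, nor whether the two fourfolds are deformation equivalent.

## 2. Construction of the symplectic extension

Let $(X,\sigma)$ be as in Theorem 1.4, and put $K=K_X$. The sheaves $\mathcal O_X(mK)$ are Cohen–Macaulay [KM, Corollary 5.25]. Kawamata–Viehweg vanishing and duality give

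$$H^1(X,\mathcal O(mK))=H^2(X,\mathcal O(mK))=0\qquad(m\ne0,1).\tag{2.1}$$

These sheaves have depth at least three. Hence, both algebraically and analytically,

$$H^i(X^\circ,\mathcal O(mK))=H^i(X,\mathcal O(mK))\qquad(i=0,1).\tag{2.2}$$

### 2.1. Local thickenings

Let $U\subset X^\circ$ be open. A *thickening* of $U$ is a formal complex manifold along $U$, locally of the form $U\times\operatorname{Spf}\mathbb C[[t]]$, with a symplectic form $\omega$ restricting to $\sigma$. Isomorphisms must preserve $\omega$ and be the identity on $U$. If $I$ is the ideal of $U$, the volume form $\omega^n$ identifies $I/I^2$ with $\mathcal O_U(-K)$.

**Lemma 2.1.** *Thickenings exist locally, and any two are locally isomorphic. The automorphism sheaf of a thickening has a complete filtration $G=G_2\supset G_3\supset\cdots$ such that $G_k/G_{k+1}$ is central in $G/G_{k+1}$ and*

$$G_k/G_{k+1}\simeq\mathcal O_U(-kK).$$

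*These identifications commute with isomorphisms of thickenings.*

*Proof.* Choose locally a function $s$ with $ds\wedge\sigma^{n-1}$ nowhere zero. Then $\sigma+dt\wedge ds$ defines a thickening.

Given any thickening, lift $s$ and define $\xi$ by $\iota_\xi\omega=ds$. Since $ds$ is nonzero on $\ker\sigma$, the field $\xi$ is transverse to $U$. The map $f\mapsto\sum_k(\xi^kf)|_U\,t^k/k!$ therefore identifies the structure sheaf with $\mathcal O_U[[t]]$, and $\xi$ with $\partial_t$. The form $\omega-dt\wedge ds$ is closed and killed by $\iota_\xi$. It is thus the pullback of its restriction $\sigma$. This proves the first assertion.

An automorphism $\varphi$ preserves $\omega^n$, so it acts trivially on $I/I^2$. Hence $v=\log\varphi^*$ is a derivation with $v(\mathcal O)\subset I$ and $v(I)\subset I^2$. It preserves $\omega$, since $\exp(jv)$ does so for all integers $j$ and is polynomial in $j$ at each finite order. The closed form $\iota_v\omega$ lies in $I\Omega^1$, and so equals $dh$ for a unique $h\in I^2$.

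Conversely, $I$ is principal, so $\{I,I\}\subset I$ and $\{I^j,I^k\}\subset I^{j+k-1}$. Every Hamiltonian in $I^2$ therefore exponentiates to an automorphism. Put $G_k=\exp(I^k)$. Since $\{I^2,I^k\}\subset I^{k+1}$, the Campbell–Hausdorff formula shows that $G_k/G_{k+1}=I^k/I^{k+1}$ and that this subgroup is central. ∎

### 2.2. The global thickening

**Proposition 2.2.** *The manifold $X^\circ$ has a thickening $\mathfrak X$, unique up to a unique isomorphism.*

*Proof.* By Lemma 2.1 and condition (b), we can cover $X$ by finitely many Stein open sets $U_i$ such that each $U_i^\circ$ has a thickening $\mathfrak U_i$. We arrange that each singular point lies in only one $U_i$. All overlaps are then Stein subsets of $X^\circ$.

For $i<j$, the isomorphisms $\mathfrak U_j\to\mathfrak U_i$ form a torsor $P_{ij}$ under $G$. Suppose that we have sections $\varphi_{ij}$ of $P_{ij}/G_k$ satisfying the cocycle condition. For $k=2$ there is nothing to choose. Since the overlaps are Stein, these sections lift to $P_{ij}/G_{k+1}$.

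By centrality, the defects $\varphi_{ij}\varphi_{jl}\varphi_{il}^{-1}$ of the lifts form a Čech two-cocycle of $\mathcal O_X(-kK)$ for our cover of the whole of $X$. It is a coboundary by (2.1). We may therefore correct the lifts so that the cocycle condition holds modulo $G_{k+1}$. The limit glues the $\mathfrak U_i$.

For two global thickenings, isomorphisms lift uniquely from one order to the next, because $H^0$ and $H^1$ of $\mathcal O_{X^\circ}(-kK)$ vanish. ∎

### 2.3. The graded ring

Let $L=I^{-1}$ on $\mathfrak X$, with its tautological section $t$, and put

$$\mathcal R=\bigoplus_mH^0(\mathfrak X,L^m),\qquad R=\bigoplus_{m\ge0}H^0(X,\mathcal O(mK)).$$

**Lemma 2.3.** *The ring $\mathcal R$ is a finitely generated domain, and $\mathcal R/(t)\subset R$ is an equality in large degrees.*

*Proof.* We have $L^m/L^{m-1}=\mathcal O_{X^\circ}(mK)$. For $m<0$ this sheaf has no $H^0$ or $H^1$. Thus $\mathcal R_m=0$ for $m<0$, and $\mathcal R_m=H^0(Q_m)$ for $m\ge0$, where $Q_m=L^m/L^{-1}$. Consider the sequences

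$$0\longrightarrow Q_{m-1}\longrightarrow Q_m\longrightarrow\mathcal O_{X^\circ}(mK)\longrightarrow0.$$

By (2.2), the spaces $H^1(Q_m)$ are finite dimensional. By (2.1), the maps $H^1(Q_{m-1})\to H^1(Q_m)$ are surjective for $m\ge2$, and hence bijective for large $m$. So $\mathcal R_m\to R_m$ is surjective for large $m$.

A graded subalgebra of finite codimension in $R$ is finitely generated. Lifts of its generators, together with $t$, generate $\mathcal R$. It is a domain because $X^\circ$ is connected. ∎

### 2.4. The symplectic form and the singularities

*Proof of Theorem 1.4.* Put $M=\operatorname{Proj}\mathcal R$. It has dimension $2n$, and $(t=0)=X$.

In the punctured cone of $M$, the Cartier divisor $t=0$ is the punctured cone $\operatorname{Spec}R\setminus\{0\}$. Étale locally this is the product of $\mathbb G_m$ with an index-one cover of $X$, so it has rational singularities. Rationality passes from a Cartier divisor to a neighbourhood of it [El], and to quotients by $\mathbb G_m$ [Bo]. Hence $M$ has rational singularities on an open set $M'\supset X$. We replace $M$ by its normalization, which leaves $M'$ unchanged.

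At $x\in X^\circ$ there are $s\in\mathcal R_d$ and $s'\in\mathcal R_{d+1}$ not vanishing at $x$. Above $x$ the cone is smooth and the $\mathbb G_m$-action is free. Thus $M$ is smooth at $x$, and $ts/s'$ is a local equation of $X$. The same element generates $I$. The natural map from $\mathfrak X$ to the completion of $M$ along $X^\circ$ is therefore an isomorphism. Also $X$ is ample, since $rX$ is the divisor of $t^r$.

For $s_0,s_1,s_2\in\mathcal R_d$, the Poisson bracket of $\mathfrak X$ satisfies

$$s_0^3\{s_1/s_0,s_2/s_0\}=s_0\{s_1,s_2\}+s_1\{s_2,s_0\}+s_2\{s_0,s_1\}$$

in every local frame of $L^d$. The left side thus belongs to $\mathcal R_{3d}$. So the bracket preserves $\mathbb C(M)$, and $\omega$ is a closed rational form on $M$, regular and nondegenerate along $X^\circ$.

Every divisor of $M$ meets the ample divisor $X$ in positive dimension, and hence meets $X^\circ$. It follows that $\omega$ has no polar divisor and $\omega^n$ has no zero divisor. Therefore $\omega$ is symplectic on $M^\circ$.

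A variety with rational singularities and a symplectic form on its smooth locus is symplectic [Na1]. Its singular locus then has only even-dimensional components [Ka, Theorem 2.3]. This applies to $M'$. Since $X\cap\operatorname{Sing}M$ is finite, a positive-dimensional component of $\operatorname{Sing}M$ would be a curve meeting $M'$, which is impossible. So $M$ has isolated singularities. At an isolated singularity of dimension at least four, two-forms extend to a resolution [vSS]. Hence $M$ is symplectic.

Let $(N,\omega_N)$ be another extension. First, $N$ is smooth at each $x\in X^\circ$. Indeed, take the local index-one cover of the divisor $X$, of degree $r$. A punctured ball in $X$ is simply connected, so the inverse image of $X$ has $r$ components meeting only at one point. This inverse image is Cohen–Macaulay, which forces $r=1$. Thus $X$ is a smooth Cartier divisor at $x$.

Proposition 2.2 now identifies the completions of $M$ and $N$ along $X^\circ$. A very ample system $|rX|$ on $N$ becomes a subsystem of $\mathcal R_r$. It contains $t^r$ and has no base point on $X$, so it defines a finite surjective morphism $M\to N$. The degree is one, since $X^{2n}=K^{2n-1}$ on both sides. It is therefore an isomorphism, and it is unique by Proposition 2.2. ∎

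## 3. The two-forms of Vega and Altair

### 3.1. The two rigid models

Let $Z$ be either model, $R$ its canonical ring and $Y=\operatorname{Spec}R\setminus\{0\}$. Subscripts on generators denote degrees. Section numbers in this subsection refer to [BDY2].

**Common properties** (§§2, 3.2, 22, 24.1). The threefold $Z$ has isolated canonical singularities, $K_Z$ is ample, and

$$K_Z^3=1/420,\qquad p_g=h^1(\mathcal O_Z)=0,\qquad h^2(\mathcal O_Z)=1.$$

The cone $Y$ is smooth except over one point $x_*$ of Vega. The other singular points of $Z$ are cyclic quotients of orders dividing $840$. Rigidity holds in the form

$$H^1(Z,T_Z)=0,\qquad H^1(U_x,T_{U_x})=0,\tag{3.1}$$

where $U_x$ is the punctured spectrum at any singular point. The deck involution $\iota$ of the quadratic extension defining $R$ acts nontrivially on $Z$.

Put $\varepsilon=4$ for Vega and $\varepsilon=5$ for Altair. Then $R_\varepsilon=\mathbb Ca$, and $D=(a=0)$ is a normal surface with $D^\circ=D\cap Z^\circ$. Its minimal resolution is the blowup of an elliptic K3 surface at the triple point of a type-IV fibre. The exceptional curve $E$ meets the exceptional locus over $D$ transversely in three points, one on each transformed component of that fibre. The canonical section $\theta$ of $D$ has degree $\varepsilon+1$ and vanishes exactly on the image of $E$.

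There is a derivation $\mathcal D$ of $R$, of degree $\varepsilon+1$, with $\mathcal Da=0$. On $a\ne0$ its only zeros lie over $x_*$ (§§22.1, 22.3).

**Vega** (§§2.2–2.3, 20.6, 20.9, 22.1–22.2). The sections $u_{10},b_{12},c_{14}$ have no common zero on $D$. There $u=\theta^2$, $v_{15}=\theta u$, $w_{17}=\theta b$ and $z_{19}=\theta c$. We have

$$\mathcal Du=-10v,\quad\mathcal Db=-12w,\quad\mathcal Dc=-14z-\tfrac{12}5av,\quad\mathcal Dh_{15}=-15n_{20},\tag{3.2}$$

and, modulo $a^4$,

$$\mathcal Dv\equiv-15u^2+\tfrac{1188}{25}a^2b,\qquad v^2\equiv u^3-\tfrac{108}{25}a^2ub+\tfrac{432}{125}a^3q_{18}.\tag{3.3}$$

Also $q^2\equiv b^3$ modulo $(a,u)$. The cone of $D$ is singular only along the orbit $\theta=b=0$, where $Z$ has index seven. In a smooth chart there, $a$ vanishes to order two and $\theta$ has a nonzero linear term.

The germ at $x_*$ is $Q/\mu_4$, where $Q\subset\mathbb C^4$ is a nondegenerate quadric cone and $\mu_4$ acts linearly and freely off the origin. The slice $a=1$ has germ $Q/\{\pm1\}$ there. The functions $u,b,c,h,s_{21}$ and $v,w,z,n$ give a basis of its cotangent space. The involution $\iota$ fixes the first five, negates the last four, and anticommutes with $\mathcal D$.

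The K3 surface has a Weierstrass equation even in the base coordinate $t$. Its reducible fibres are IV at $\infty$, $I_8$ at $0$, and $I_5$ at $\pm1$. The zero section $O$ and a section $A$ of infinite order are invariant under $t\mapsto-t$. Let $T_0,\dots,T_7$ be the $I_8$ cycle. The resolution of $D$ contracts:

- a chain $(T_1,T_2,A,C',O)$ of type $[2,2,2,3,2]$, where $C'$ meets $E$;
- two $(-3)$-curves meeting $E$;
- three $A_4$ chains, namely $(T_4,\dots,T_7)$ and one in each $I_5$ fibre.

The group $\operatorname{Cl}(D)$ is torsion free.

**Altair** (§§2.4–2.5, 21.1, 21.4, 21.7, 22.4, B.2–B.3). The group $\operatorname{Cl}(Z)$ is torsion free. After halving degrees, the even section ring of $D$ is the complete intersection in $\mathbb C[\theta_3,b_4,z_7,P_8,q_9]$ obtained by putting $\kappa=8/11$ in

$$\begin{aligned}
f&=P^2-zq-\tfrac14b^4+\tfrac{1-\kappa}4\theta^4b,\\
g&=q^2-bz^2+\kappa\theta zP+(1-\tfrac\kappa2)\theta^2b^3+\tfrac{\kappa^2}{16}\theta^6.
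\end{aligned}\tag{3.4}$$

Its punctured spectrum is singular along exactly six orbits, each with a transverse node. The curve $E$ meets the $(-3)$-curves of one chain $[3,2,2]$ and of two chains $[2,3,2]$.

In the original grading, the generators of $R$ restrict to $D$ as $u_{12}=\theta^2$, $w_{14}=-\theta b$, $p_{16}=P$, $v_{18}=\theta u$ and $y_{20}=\theta z$. We have

$$\begin{gathered}
\mathcal Db=8w,\quad\mathcal Du=-12v,\quad\mathcal Dz=-14y,\quad\mathcal De_{15}=6ap-15r_{21},\\
\mathcal Dv=-18u^2+\tfrac{39}4a^2z,\qquad 2uw+\tfrac12a^2p+2bv+ar=0,
\end{gathered}\tag{3.5}$$

and, modulo $a^2$,

$$w^2\equiv b^2u+abe,\qquad\mathcal Dw\equiv14bu+\tfrac{17}2ae,\qquad\mathcal Dy\equiv-20uz-\tfrac{29}2aj_{21}.\tag{3.6}$$

Also $j^2\equiv z^3$ modulo $(a,u)$.

### 3.2. The two-form on the smooth cone

Let $\mathcal E$ be the Euler field. By (3.2) and (3.5), $\mathcal D$ and $-\theta\mathcal E$ agree on three algebraically independent functions on the cone of $D$. They are therefore equal there. So the bivector

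$$\Pi=a^{-1}\mathcal E\wedge\mathcal D$$

is regular on $Y^\circ$ and has degree one. It defines a section $\sigma$ of $T_Z\otimes K_Z=\Omega_Z^2$ on $Z^\circ$. Up to a scalar, $\Pi$ is the canonical Poisson structure of [BDY2, §7.1]. A slice to an orbit in $Y^\circ$ is a smooth index-one cover of $Z$, and the pullback of $\sigma$ to it vanishes exactly where $\Pi$ does.

**Proposition 3.1.** *The bivector $\Pi$ has no zero on $Y^\circ$.*

*Proof.* On $a\ne0$, a zero of $\Pi$ is a zero of $\mathcal D$, since $\mathcal Da=0$ and $\mathcal Ea\ne0$. No such zero lies in $Y^\circ$.

Suppose that $\Pi$ vanishes along an orbit in $a=0$. Work in the regular local ring of that orbit, with maximal ideal $\mathfrak m$. Lift $\theta$ and write $\mathcal D=a\xi-\theta\mathcal E$. Then $\xi(a)=\varepsilon\theta$ and $\Pi=\mathcal E\wedge\xi$. Thus $\xi$ preserves $\mathfrak m$, and

$$\theta,u\in\mathfrak m,\qquad\mathcal D(\mathfrak m^k)\subset\mathfrak m^{k+1}\quad(k\ge0).$$

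In particular $v\in\mathfrak m^2$ and $\mathcal Dv\in\mathfrak m^3$.

*Vega, $b\in\mathfrak m$.* Here $a\in\mathfrak m^2$, so $\theta=\xi(a)/4\in\mathfrak m^2$. This contradicts the nonzero linear term of $\theta$.

In the remaining cases the cone of $D$ is smooth, so $a\notin\mathfrak m^2$.

*Vega, $b\notin\mathfrak m$.* The first formula in (3.3) gives $u^2\equiv\frac{396}{125}a^2b$ modulo $\mathfrak m^3$. Since $v^2\in\mathfrak m^4$, the second then gives $ub\equiv3aq$ modulo $\mathfrak m^2$. Squaring and using $q^2\equiv b^3$ yields $396/125=9$, which is false.

*Altair, $b\in\mathfrak m$.* Then $z$ is a unit, by (3.4). From $\mathcal Dv\in\mathfrak m^3$ we get $u^2\equiv\frac{13}{24}a^2z$ modulo $\mathfrak m^3$. Since $y=-\mathcal Dz/14\in\mathfrak m$, we also have $\mathcal Dy\in\mathfrak m^2$, so $uz\equiv-\frac{29}{40}aj$ modulo $\mathfrak m^2$. Squaring and using $j^2\equiv z^3$ yields $(29/40)^2=13/24$, which is false.

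*Altair, $b\notin\mathfrak m$.* Since $w=\mathcal Db/8\in\mathfrak m$, both $w^2$ and $\mathcal Dw$ lie in $\mathfrak m^2$. By (3.6), $u\in\mathfrak m^2$ and $e\in\mathfrak m$. Then $v\in\mathfrak m^3$, and the formula for $\mathcal Dv$ gives $z\in\mathfrak m$. The last relation in (3.5) gives $\frac12ap+r\in\mathfrak m^2$, while $6ap-15r=\mathcal De\in\mathfrak m^2$. Hence $p\in\mathfrak m$. But $\theta=z=P=0$ and $b\ne0$ contradict $f=0$. ∎

### 3.3. The singular points

**Proposition 3.2.** *For both models, $\sigma$ is nondegenerate.*

*Proof.* Proposition 3.1 gives (a). At a point $\mathbb C^3/\mu_r$ it also shows that the pullback of $\sigma$ is nonzero at the origin. Choose an eigencoordinate $s$ with $ds\wedge\sigma\ne0$, and give a new coordinate $t$ the inverse character. Then $\sigma+dt\wedge ds$ is an invariant symplectic form. The action is free over $\mathbb C^3\setminus\{0\}$, so the quotient gives (b).

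It remains to treat $x_*$. By Artin approximation we may take its formal description to be analytic. Choose coordinates with $Q=(\sum x_i^2=0)$, and let $\nu$ be the residue volume form. The restriction of $\mathcal D$ to the slice $a=1$ lifts to a vector field on $Q$, and $\sigma$ is a unit times $\iota_{\mathcal D}\nu$. The linear part $\mathsf A$ of this field lies in $\mathfrak{so}_4\oplus\mathbb C\cdot\mathrm{id}$. Closedness of $\sigma$ makes its scalar part zero.

We claim that $\mathsf A$ is invertible. The cotangent space of $Q/\{\pm1\}$ is

$$W=\operatorname{Sym}^2(\mathbb C^4)^*\big/\mathbb C\textstyle\sum x_i^2.$$

It has dimension nine and carries a nondegenerate quadratic form for which $\mathsf A$ is skew. On the tangent cone, $\iota$ is induced by a similitude of $\mathbb C^4$, so it multiplies this form by $\pm1$. Its eigenspace $W_+$ has dimension five and cannot be isotropic. Hence the sign is $+1$, and $W_+\perp W_-$.

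The operator $\mathsf A$ exchanges $W_+$ and $W_-$. By (3.2), the block $W_+\to W_-$ has rank four. The other block is minus its adjoint, so $\mathsf A$ has rank eight on $W$. If $\mathsf A$ were singular on $\mathbb C^4$, it would kill two independent linear forms, and hence a three-dimensional subspace of $W$. This proves the claim.

Expand the closed form $\sigma$ into homogeneous terms $\sigma_k$, where $k\ge2$. If $\mathcal E_Q$ is the Euler field of $Q$, then $\sigma=d\beta$ with $\beta=\sum_kk^{-1}\iota_{\mathcal E_Q}\sigma_k$. The sheaf $\Omega_Q^1$ has projective dimension one, hence depth two at the origin. So $\beta$ is the restriction of a holomorphic one-form $\widetilde\beta$ on $(\mathbb C^4,0)$. By averaging we take $\widetilde\beta$ to be $\mu_4$-invariant.

Put $\omega=d\widetilde\beta$. Its constant term restricts to a nonzero multiple of $\iota_{\mathsf A}\nu$. The identity

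$$\iota_{x_1\partial_2-x_2\partial_1}(dx_1\wedge\cdots\wedge dx_4)=-\Bigl(\sum x_i\,dx_i\Bigr)\wedge dx_3\wedge dx_4$$

and its permutations show that $\iota_{\mathsf A}\nu$ is, up to a scalar, the restriction of the Hodge dual $*\mathsf A$. A constant two-form is determined by its restriction to $Q^\circ$, and $\operatorname{Pf}(*\mathsf A)=\operatorname{Pf}(\mathsf A)\ne0$. Thus $\omega$ is symplectic near the origin. Its quotient by $\mu_4$ gives (b). ∎

The form $\sigma$ is unique up to a scalar, since $h^2(\mathcal O_Z)=1$. Theorem 1.4 therefore gives the existence and uniqueness of $M=M_Z$.

## 4. The topology of the two fourfolds

### 4.1. The second Betti number

**Proposition 4.1.** *The fourfold $M$ is $\mathbb Q$-factorial and terminal, $b_2(M)=3$, and $h^i(\mathcal O_M)=1,0,1,0,1$ for $i=0,\dots,4$.*

*Proof.* Vanishing gives $H^i(M,\mathcal O(-Z))=0$ for $i<4$. Hence $h^i(\mathcal O_M)=h^i(\mathcal O_Z)$ for $i\le2$, and duality gives the other two values. A symplectic variety whose singular locus has codimension at least four is terminal [Na2].

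By (3.1) and the local cohomology sequence, $H^1(Z^\circ,T_Z)=0$. By (2.2) and duality, $h^1(Z^\circ,K_Z)=1$. The normal sequence and the isomorphism $T_M\simeq\Omega_M^1$ on $M^\circ$ give

$$h^1(Z^\circ,\Omega_M^1|_{Z^\circ})\le1.\tag{4.1}$$

Let $M'\to M$ be a small projective $\mathbb Q$-factorialization [BCHM], and let $H$ be the pullback of $Z$. Then $H^2(M')$ is a pure Hodge structure with $h^{2,0}=1$. It carries the Beauville–Bogomolov form $\mathsf q$, which has signature $(1,h^{1,1}-1)$ on real $(1,1)$-classes and satisfies $\alpha^4=c\,\mathsf q(\alpha)^2$ with $c>0$ [BL, §5].

Choose a smooth projective surface $S\subset Z^\circ$ in a very ample system $|mK_Z|$. The restriction $H^{1,1}(M')\to H^{1,1}(S)$ factors through the space in (4.1). Its image is therefore spanned by $H|_S$.

Let $\alpha$ be a real $(1,1)$-class with $\mathsf q(\alpha,H)=0$. Then $\alpha H^3=0$, so $\alpha|_S=0$ and $\alpha^2H^2=0$. This gives $\mathsf q(\alpha)=0$, and hence $\alpha=0$. Thus $h^{1,1}(M')=1$, so $M'=M$ and $b_2(M)=3$. ∎

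### 4.2. Reduction to the polar curve

We use the following Lefschetz theorem [GM, Part II, §1.2]. Let $V\subset\mathbb P^N$ be smooth, connected and locally closed, and let $\Lambda$ be a linear subspace of codimension less than $\dim V$. Then the intersection of $V$ with a small metric neighbourhood of $\Lambda$ is connected, and its fundamental group surjects onto $\pi_1(V)$.

For $r$ large and divisible, a general section in $R_r$ cuts out a smooth projective curve $C\subset D^\circ$. By Lemma 2.3, $C$ is set-theoretically a linear section of codimension two of $Z$ and of codimension three of $M$. Its fundamental group thus surjects onto those of $Z^\circ$ and $M^\circ$. Consequently both maps

$$\pi_1(D^\circ)\longrightarrow\pi_1(Z^\circ)\longrightarrow\pi_1(M^\circ)\tag{4.2}$$

are surjective.

The image of $E$ supports an ample divisor on $D$. It is a rational curve with one branch through each of three singular points. The Lefschetz theorem and van Kampen's theorem show that $\pi_1(D^\circ)$ is generated by the three local fundamental groups, and that

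$$m_0m_1m_2=1.\tag{4.3}$$

Here the $m_i$ are meridians of the three $(-3)$-curves, with $m_0$ at the point of index seven.

The local group of a chain $[b_1,\dots,b_k]$ is cyclic and is generated by an end meridian. Its meridians satisfy $\mu_{i-1}\mu_{i+1}=\mu_i^{b_i}$, with $\mu_0=\mu_{k+1}=1$ [Mu].

### 4.3. Vega: a rational curve through two singular points

**Proposition 4.2.** *For Vega, $\pi_1(Z^\circ)=1$.*

*Proof.* The local group of the chain $(T_1,T_2,A,C',O)$ maps to $\pi_1(Z^\circ)$ through the local group $\mathbb Z/7$ of $Z$. The meridian of $T_2$ is the square of a generator, so it generates the image.

The curve $T_3$ meets the exceptional locus only in $T_2$ and $T_4$. Removing these two points leaves an annulus in $D^\circ$ joining their meridians. The meridian of $T_4$ has order dividing five. Hence the first local group has trivial image.

By (4.3), $\pi_1(Z^\circ)$ is now cyclic of order dividing three. If it were nontrivial, (4.2) would give a connected cyclic étale cover of $D^\circ$, and hence torsion in $\operatorname{Cl}(D)$. ∎

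### 4.4. Altair: a deformation of the quintic surface

For Altair we find the required annulus on another surface of the family (3.4).

**Lemma 4.3.** *For Altair, $m_0=1$ in $\pi_1(D^\circ)$.*

*Proof.* Let $D_\kappa\subset\mathbb P(3,4,7,8,9)$ be defined by (3.4). Let $D_\kappa^*$ be the open set over which its cone is smooth and the $\mathbb G_m$-action is free. These sets form a smooth family, and $D_{8/11}^*=D^\circ$.

For every $\kappa$, the $z$-vertex is the quotient by $\mu_7$ of a smooth point with coordinates $\theta,P$. Call $\kappa$ *good* if this local group has trivial image in $\pi_1(D_\kappa^*)$. A null-homotopy is compact, so goodness is an open condition.

On $\theta b\ne0$, put $\theta=1$ and use the coordinates $B=b^3$, $U=bP$, $V=b^2z$ and $q$. The equations become

$$\begin{aligned}
F&=U^2-Vq-\tfrac14B^2+\tfrac{1-\kappa}4B,\\
G&=Bq^2-V^2+\kappa UV+(1-\tfrac\kappa2)B^2+\tfrac{\kappa^2}{16}B.
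\end{aligned}$$

*Step 1: the value $\kappa=-8/3$ is good.* Put $c=\sqrt{12}$. This surface contains the line

$$B=-\tfrac{16}3,\qquad U=c-2q,\qquad V=4(q-c).$$

Along it, $F_UG_q-F_qG_U=64(cq-8)$. So the surface is smooth along the line except possibly at $q_0=2c/3$. At that point $d(F+\frac3{16}G)=0$. In the increments of the coordinates put

$$x_1=U-\tfrac14V,\quad x_2=q+\tfrac12V,\quad x_3=q+B/q_0,\quad x_4=q.$$

The quadratic part of $F+\frac3{16}G$ is $x_1^2-x_2^2+x_3^2-x_4^2$. The linear part of $F$ is a nonzero multiple of $12x_1+30x_2-43x_3-11x_4$. Since $12^2-30^2+43^2-11^2\ne0$, the point is a node.

The line minus this node is an annulus in $D_\kappa^*$. The loop at its finite end has order dividing two. As $q\to\infty$, the line tends to the $z$-vertex. Since $z$ is a nonconstant linear function of $q$, the loop at infinity has nontrivial monodromy on $z^{1/7}$. It therefore generates the local group of order seven, whose image must be trivial.

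*Step 2: transport to $\kappa=8/11$.* The family $D_\kappa^*$ is a locally trivial fibration outside finitely many values of $\kappa$ [Ve]. By Step 1 and openness, all but finitely many values are good. It remains to prove local triviality at $8/11$.

Two of the six singular orbits are $\theta=z=q=0$, $P=\pm b^2/2$. They are singular for all $\kappa$. For the other four, let $\rho$ be a root of $\kappa(\rho^2+4\rho+1)=4(\rho+1)$, and put $\lambda=\kappa/(1+\rho)$. Substitution gives $F=G=0$ and $dG=\lambda\,dF$ at

$$B=-\frac\lambda{2\rho},\qquad q^2=\frac{\lambda^2(\rho+2)}8,\qquad V=\frac q\rho,\qquad U=\frac{(1+\rho)q}{2\rho}.$$

At $\kappa=8/11$ the roots are $3$ and $-3/2$. They give four distinct singular points, which vary holomorphically with $\kappa$.

Thus all six nodes persist. By the equivariant Morse lemma with parameters, the proper family $D_\kappa$ is locally trivial at every point of $D_{8/11}$. So $D_\kappa^*$ is topologically trivial near $8/11$, and this value is good. ∎

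**Proposition 4.4.** *For Altair, $\pi_1(Z^\circ)=1$.*

*Proof.* The meridian $m_0$ generates the local group of $[3,2,2]$. In each chain $[2,3,2]$ the central meridian is the square of a generator $g_i$. By Lemma 4.3 and (4.3), $\pi_1(Z^\circ)$ is generated by $g_1,g_2$, and

$$g_1^8=g_2^8=g_1^2g_2^2=1.$$

The element $g_1^2$ is central, and the quotient by it is generated by two involutions. So the group is solvable, with finite abelianization. That abelianization is trivial because $\operatorname{Cl}(Z)$ is torsion free. Hence the group is trivial. ∎

## 5. Automorphisms and completion of the proofs

### 5.1. The automorphism groups

**Proposition 5.1.** *For both models, $\operatorname{Aut}Z=\{1,\iota\}$ and $\iota^*\sigma=-\sigma$.*

*Proof.* The finite group $\operatorname{Aut}Z$ preserves $D$ and the line field $\ker\sigma$. This field is generically transverse to $D$, since $\xi(a)=\varepsilon\theta\ne0$ in the notation of Section 3.2. It is tangent to $D$ along $\theta=0$.

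Suppose that a nontrivial automorphism fixes $D$ pointwise. Along $D^\circ$ it has a unique invariant line transverse to $D$. This line equals $\ker\sigma$ generically, hence everywhere on $D^\circ$, contradicting the tangency. So $\operatorname{Aut}Z$ acts faithfully on $D$. It suffices to show that the polarized surface $D$ has at most one nontrivial automorphism, and that this automorphism negates its two-form.

For Vega, an automorphism preserves $E$ and each curve of the asymmetric chain $[2,2,2,3,2]$. It therefore acts on the K3 surface, preserving the elliptic fibration and the sections $O,A$. The positions of the reducible fibres force the action $t\mapsto\pm t$ on the base. After composing with the base involution if necessary, it is an automorphism of the generic fibre fixing $O$ and $A$. Since $A$ has infinite order, it is the identity. The base involution negates $dt$, and hence the two-form.

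For Altair, an automorphism lifts to the graded ring (3.4). It scales $\theta$ and $b$. Besides scaling $z,P,q$, it could add multiples of $\theta b,b^2,\theta^3$ to them, respectively. The monomials $\theta bq$, $b^2P$ and $\theta^3z$ are absent from $f$, so these additions vanish.

Using the grading, we may assume that $\theta$ is fixed. Then $g$ is fixed, and $b$ is multiplied by a cube root of unity, which the grading also removes. The two equations now leave only $(z,P,q)\mapsto\pm(z,P,q)$. The two-form of $D$ is $\theta$ times the residue form of the complete intersection, and the negative sign negates it. ∎

### 5.2. Proof of Theorem 1.1

Existence and uniqueness were proved in Section 3. Part (2) follows from (4.2) and Propositions 4.2 and 4.4. Thus $M$ has no nontrivial connected quasi-étale cover. By Proposition 4.1 and Hodge symmetry on a resolution, its reflexive forms are spanned by $1,\omega,\omega^2$. The fourfold $M$ is singular because its divisor $Z$ is not Gorenstein. This proves (1).

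The group $\operatorname{Cl}(M)$ is finitely generated of rank one by Proposition 4.1, and torsion free by (2). Suppose that $Z\sim kT$ with $k\ge1$. The local fundamental groups of $Z$ have orders dividing $840$, so $840\,T|_Z$ is Cartier. Since the singularities are isolated, $K_Z\cdot T|_Z$ is represented by an integral one-cycle. Hence $840\,K_Z\cdot(T|_Z)^2=2/k^2$ is an integer, and $k=1$. Also $h^0(M,\mathcal O(Z))\le1+p_g(Z)=1$. This proves (3).

By (3), every automorphism of $M$ preserves $Z$. Conversely, an automorphism of $Z$ scales $\sigma$, and so extends uniquely to $M$ by Theorem 1.4. Proposition 5.1 now gives (4). ∎

### 5.3. Proof of Theorem 1.2

Let $N$ be a projective locally trivial deformation of $M$. It has the same singularities as $M$, and $b_2(N)=3$ and $\pi_1(N^\circ)=1$.

Let $\widetilde N$ be a resolution with $k$ exceptional divisors. Locally trivial families admit simultaneous resolutions, so $b_2(\widetilde N)-k$ is a deformation invariant. For a $\mathbb Q$-factorial projective variety with rational singularities, this number equals $b_2$ [BL, §§2 and 4]. It is therefore three. Since $h^{2,0}(\widetilde N)=1$, the group $\operatorname{Cl}(N)$ has rank one.

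It suffices to show that a birational map or a quasi-étale morphism between $N$ and a projective symplectic variety $N'$ is an isomorphism.

Suppose first that $N'$ is birational to $N$. A $\mathbb Q$-factorial terminalization $N''$ of $N'$ is isomorphic to $N$ in codimension one, since both are terminal with trivial canonical class. Their class groups have rank one, so ample classes correspond and $N''\simeq N$. The morphism $N''\to N'$ then contracts no curve and is an isomorphism.

A quasi-étale morphism $N'\to N$ is an isomorphism because $\pi_1(N^\circ)=1$.

Finally, let $N\to N'$ be quasi-étale. The inverse image of $N'^\circ$ has complement of codimension at least two in $N^\circ$, so it is simply connected. The morphism is therefore Galois. Its group preserves the symplectic form and an ample class, and so acts trivially on $H^2(N,\mathbb Q)$. By a theorem of Denisi and Onorati [DO], the group of automorphisms acting trivially on the torsion-free part of $H^2$ is invariant under locally trivial deformations of primitive symplectic varieties. For $M$ this group is trivial by Theorem 1.1(4). Hence $N\simeq N'$.

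No variety in this deformation class has a Lagrangian fibration, since its Picard number is one. ∎

### 5.4. Proof of Corollary 1.3

Adjunction gives $K_X=X|_X$. So $X$ is a canonical model of volume $X^4$, and $X^4\ge1/420$ by [BDY1, Theorem 1.1].

Suppose that equality holds. Vanishing gives $H^2(X,\mathcal O_X)=H^2(M,\mathcal O_M)\ne0$, so $X$ is not a hypersurface $X_{46}$. By [BDY2, Theorem 1.1], it is Vega or Altair. The uniqueness in Theorem 1.1 then identifies $M$. Conversely, both pairs $(M_Z,Z)$ have degree $K_Z^3=1/420$. ∎
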